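\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\kb}{\overline{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Indecomposables with a prescribed residue algebra]{Counting indecomposable modules with a prescribed residue division algebra over hereditary algebras}
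\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Lambda$ be a finite dimensional hereditary algebra, or the tensor algebra of any species, over an infinite perfect field $k$. We first determine the dimension vectors of the absolutely indecomposable $\Lambda$-modules. We then compute, for every dimension vector and every finite dimensional division algebra $D$ over $k$, the number of indecomposable modules $X$ with $\End(X)/\rad\End(X)\cong D$. The answer involves only a root system with a Galois action and finitely many Schur indices. For $k=\mathbb{C}((t))$ it specializes to a recent theorem of Fei. For a quiver and a root $d$ of negative norm, it says that $D$ occurs in dimension $d$ exactly when $\dim_k D$ divides all coordinates of $d$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Lambda$ be a finite dimensional hereditary algebra over a field $k$. When $k$ is algebraically closed, V.~Kac \cite{Kac80,Kac83} showed that the dimension vectors of the indecomposable $\Lambda$-modules are the positive roots of a Kac--Moody root system. Over other fields an indecomposable module $X$ has a second basic invariant, its \emph{residue division algebra}
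\[
\Delta(X):=\End_\Lambda(X)/\rad\End_\Lambda(X),
\]
which governs the way $X$ breaks up under extension of scalars. The arithmetic form of Kac's problem asks which division algebras occur in a given dimension vector, and how often.

Over a finite field, $\Delta(X)$ is a field. The dimension vectors were found by B.~Deng and J.~Xiao \cite{DX} and by A.~Hubery \cite{Hub}, and Deng and J.~Du \cite{DD} identified the degree of $\Delta(X)$ with the length of a Frobenius orbit. V.~Dlab and C.~M.~Ringel \cite{DR76,Rin} developed the representation theory of finite type, tame type and rank two over general fields; see \cite{DR78} for an explicit classification over $\mathbb{R}$. A.~Schofield \cite{Sch} showed that real root representations of quivers are defined over the prime field. V.~Hoskins and F.~Schaffhauser \cite{HS} described the Brauer classes attached to rational points of moduli spaces of stable representations. Recently J.~Fei \cite[Theorem A]{Fei} solved the problem in all dimension vectors for acyclic species over a Laurent series field with algebraically closed residue field of characteristic zero. As in the finite case, the Galois group there is procyclic and all Brauer groups vanish, so $\Delta(X)$ is determined by one integer.

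In this paper we solve the problem over every infinite perfect field, in particular over $\mathbb{Q}$, $\mathbb{Q}_p$ and $\mathbb{R}$, for all division algebras and all dimension vectors (Theorem \ref{absolute} and Theorem \ref{main}). The species may have noncommutative vertex algebras, loops and oriented cycles. Two features appear that are invisible when the Brauer groups vanish. Schur indices impose divisibility conditions on the roots, and for an isotropic root these conditions have to be imposed on its primitive part. The theorems say that there is no further obstruction.

The proof has three steps. First we treat the roots of the fundamental region, where one can use generic representations. Next we show that the number of absolutely indecomposable modules does not depend on the orientation (Theorem \ref{duality}). For this we dualize a bimodule one composition factor at a time, and check that the radical of the algebra acting on a factor has the same effect on the factor and on its dual. This reduces the count to a semisimple algebra. Finally we apply these results to $\Lambda\otimes_kD$ and descend to $\Lambda$.

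We do not treat imperfect fields. The answer there is necessarily different (Remark \ref{imperfect}).

\section{Preliminaries}
\begin{convention}
The field $k$ is infinite and perfect, $|k|$ is its cardinality, and $\Gamma:=\Gal(\kb/k)$. A bar over a $k$-vector space denotes extension of scalars to $\kb$. Modules and bimodules are finite dimensional, $k$ acts centrally on bimodules, and $M^*:=\Hom_k(M,k)$. Modules are counted up to isomorphism, and all counts are cardinal numbers.
\end{convention}

\subsection{Species and their quivers}\label{species}
By a \emph{species} we mean a pair $(R,N)$ consisting of a finite dimensional semisimple $k$-algebra $R$ and an $R$-bimodule $N$. Let $\Lambda:=T_R(N)$ be its tensor algebra. A $\Lambda$-module is an $R$-module $V$ together with an element of
\[
M(N,V):=\Hom_R(N\otimes_RV,V).
\]
This space is a bimodule over $\End_R(V)$. The isomorphism classes of module structures on $V$ are the orbits of $\End_R(V)^\times$ acting by conjugation, and endomorphism algebras are centralizers. Since $k$ is perfect, every finite dimensional hereditary $k$-algebra has the form $T_R(N)$ (see \cite[Chapter 8]{DK}).

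Let $S_u$, $u\in I$, be the simple $\overline{R}$-modules. Let $Q$ be the quiver with vertex set $I$ in which the number of arrows $v\to u$ is the multiplicity of $S_u$ in $\overline{N}\otimes_{\overline R}S_v$. Then $\overline{\Lambda}$ is Morita equivalent to $\kb Q$. The group $\Gamma$ permutes $I$ and preserves the numbers of arrows. Its orbits on $I$ correspond to the simple factors of $R$.

\begin{notation}
For an $R$-module or $\Lambda$-module $V$, the vector $\dv V\in\Z^I$ records the multiplicities of the $S_u$ in $\overline V$. We write $m_u$ for the Schur index of the simple factor of $R$ corresponding to $u$, and
\[
L:=\{\alpha\in\Z^I:\alpha\text{ is $\Gamma$-invariant and }m_u\mid\alpha_u\text{ for all }u\in I\}.
\]
\end{notation}
The simple $R$-module corresponding to $u$ has dimension vector $m_u\sum_{v\in\Gamma u}e_v$. So $\dv$ is a bijection from isomorphism classes of $R$-modules to $L\cap\Z_{\geq0}^I$.

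A semisimple algebra is symmetric. Hence $\Hom_R(U,V)^*\cong\Hom_R(V,U)$ naturally in $U$ and $V$, and $N^*\otimes_R-$ is left adjoint to $N\otimes_R-$. This gives isomorphisms of $\End_R(V)$-bimodules
\begin{equation}\label{dualspace}
M(N,V)^*\cong\Hom_R(V,N\otimes_RV)\cong M(N^*,V).
\end{equation}
Replacing a direct summand of $N$ by its dual reverses the corresponding arrows of $Q$.

\subsection{Roots}
Put $q(\alpha):=\sum_u\alpha_u^2-\sum_{v\to u}\alpha_v\alpha_u$, and let $(\cdot,\cdot)$ be the symmetric form with $(\alpha,\alpha)=2q(\alpha)$. The Weyl group is generated by the reflections $s_u(\alpha):=\alpha-(\alpha,e_u)e_u$ at the vertices without loops. The \emph{fundamental region} $\mathcal F$ consists of the nonzero $\alpha\in\Z_{\geq0}^I$ that have connected support and satisfy $(\alpha,e_u)\leq0$ for all $u$.

The set $\Phi^+$ of positive roots consists of the \emph{real} roots, which are the positive Weyl translates of the $e_u$ with $u$ loop-free, and the \emph{imaginary} roots, which are the Weyl translates of the elements of $\mathcal F$. Every root has connected support, and $s_u$ permutes $\Phi^+\setminus\{e_u\}$. We use the following results over $\kb$ (see \cite{Kac80,Kac83,KR}, and \cite{CBl} for extended Dynkin quivers).

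\begin{fact}\label{kac}
The dimension vectors of the indecomposable $\kb Q$-modules are the elements of $\Phi^+$. A real root is the dimension vector of exactly one indecomposable $\kb Q$-module.
\end{fact}

\begin{fact}\label{fund}
Let $\alpha\in\mathcal F$, so that $q(\alpha)\leq0$.
\begin{enumerate}[(i)]
\item If $q(\alpha)<0$, then some $\kb Q$-module of dimension $\alpha$ has endomorphism algebra $\kb$.
\item If $q(\alpha)=0$, then the support of $\alpha$ is an extended Dynkin quiver, possibly a single loop, and $\alpha=n\delta$ with $\delta\in\mathcal F$ indivisible. Some module of dimension $\delta$ has endomorphism algebra $\kb$. Every indecomposable module of dimension $n\delta$ has exactly one submodule of dimension $\delta$.
\end{enumerate}
\end{fact}
The last assertion follows from the structure of tubes. If the support is acyclic, the module is regular, a submodule of dimension $\delta$ is regular too, and the regular submodules form a chain. If the support is an oriented cycle, the module is uniserial.

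\subsection{Algebras over a perfect field}
We call a finite dimensional $k$-algebra $E$ \emph{absolutely local} if $E/\rad E=k$. The following statements are standard (see \cite{DK,Pie}).

\begin{fact}\label{sep}
Let $E$ be a finite dimensional $k$-algebra.
\begin{enumerate}[(i)]
\item The radical of $E$ commutes with extension of scalars, and $E=E_0\oplus\rad E$ for a semisimple subalgebra $E_0$.
\item If $E$ is semisimple, every derivation from $E$ to an $E$-bimodule is inner.
\item (Noether--Deuring) Two modules that become isomorphic over an extension field are isomorphic.
\end{enumerate}
\end{fact}
By (i), a module $X$ is \emph{absolutely indecomposable}, that is, $\overline X$ is indecomposable, if and only if $\End(X)$ is absolutely local.

\begin{lemma}\label{avoid}
A finite dimensional $k$-vector space $V$ is not contained in a union of fewer than $|k|$ proper Zariski closed subsets of $\overline V$.
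\end{lemma}
\begin{proof}
Choose coordinates on $V$, and for each subset choose a nonzero polynomial vanishing on it. A given polynomial becomes identically zero for only finitely many values of the first coordinate. So some value in $k$ leaves all the polynomials nonzero, and we conclude by induction on $\dim V$.
\end{proof}

\section{Main Results}
Throughout this section $\Lambda=T_R(N)$ is as in Section \ref{species}.

\subsection{Absolutely indecomposable modules}
\begin{notation}
For $\alpha\in\Phi^+$ put $\widehat\alpha:=\alpha$ if $q(\alpha)\neq0$, and $\widehat\alpha:=\alpha/\gcd_u(\alpha_u)$ if $q(\alpha)=0$. For $\alpha\in\Z^I$ let $a_N(\alpha)$ be the number of absolutely indecomposable $\Lambda$-modules of dimension $\alpha$, and put
\[
c(\alpha):=\begin{cases}
1&\text{if $\alpha\in\Phi^+$ is real and $\widehat\alpha\in L$},\\
|k|&\text{if $\alpha\in\Phi^+$ is imaginary and $\widehat\alpha\in L$},\\
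0&\text{otherwise}.
\end{cases}
\]
\end{notation}

\begin{theorem}\label{absolute}
We have $a_N(\alpha)=c(\alpha)$ for every $\alpha\in\Z^I$.
\end{theorem}
This theorem is proved in Sections \ref{reflections} and \ref{dualitysection}.

\subsection{Prescribing the residue division algebra}\label{prescribe}
Let $D$ be a finite dimensional division algebra over $k$, with centre $K$ and $\dim_KD=m^2$. Fix a $k$-embedding $K\subset\kb$ and put $\Gamma_K:=\Gal(\kb/K)$. The algebra
\[
\Lambda_D:=\Lambda\otimes_kD=T_{R\otimes D}(N\otimes D)
\]
is the tensor algebra of a species over $K$. Since $\Lambda_D\otimes_K\kb\cong\overline\Lambda\otimes_{\kb}M_m(\kb)$, its quiver is again $Q$. Let $L_D\subset\Z^I$ be its lattice.

Explicitly, regard the simple factor of $R$ corresponding to $u$ as a central simple algebra $R_u$ over the subfield $k_u\subset\kb$ through which its centre acts on $S_u$. Let $m_u(D)$ be the Schur index of
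\[
(R_u\otimes_{k_u}F)\otimes_F(D\otimes_KF),\qquad F:=k_uK.
\]
Then
\[
L_D=\{\alpha\in\Z^I:\alpha\text{ is $\Gamma_K$-invariant and }m_u(D)\mid\alpha_u\text{ for all }u\in I\}.
\]

\begin{notation}
For $\alpha\in L_D$ and $d\in\Z^I$ put
\[
\cN_D(\alpha):=m\sum_{\sigma\in\Gamma/\Gamma_K}\sigma\alpha,\qquad
\cR(d,D):=\{\alpha\in\Phi^+:\widehat\alpha\in L_D,\ \cN_D(\alpha)=d\}.
\]
Let $\nu(d,D)$ be the number of indecomposable $\Lambda$-modules $X$ such that $\dv X=d$ and $\Delta(X)\cong D$ as $k$-algebras.
\end{notation}
The set $\cR(d,D)$ is finite, since its elements satisfy $0\leq\alpha\leq d$.

\begin{theorem}\label{main}
Let $d\in\Z^I$ and let $D$ be as above.
\begin{enumerate}[(i)]
\item If $\cR(d,D)$ contains an imaginary root, then $\nu(d,D)=|k|$.
\item Otherwise $\nu(d,D)$ is the number of $\Gamma$-orbits in $\Phi^+$ that contain an element of $\cR(d,D)$ whose stabilizer is exactly $\Gamma_K$.
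\end{enumerate}
\end{theorem}
The proof is in Section \ref{descent}. The following consequence is immediate.

\begin{corollary}
The numbers $\nu(d,D)$ depend only on $R$ and on the quadratic form $q$ on $\Z^I$. In particular, they do not depend on the orientation of the species.
\end{corollary}

\begin{remark}
Let $k=k_0((t))$ with $k_0$ algebraically closed of characteristic zero. Then $D=K$, all Schur indices are $1$, and $\widehat\alpha\in L_D$ says only that $\alpha$ is $\Gamma_K$-invariant. For acyclic $Q$, Theorem \ref{main} then becomes \cite[Theorem A]{Fei}.
\end{remark}

\begin{example}
Let $k=\mathbb R$ and $R=\mathbb R\times\mathbb H$, and let $N=\mathbb H^r$, viewed as an $(\mathbb H,\mathbb R)$-bimodule. Then $Q$ has two vertices and $2r$ parallel arrows. We have
\[
L_{\mathbb R}=\Z\times2\Z,\qquad L_{\mathbb C}=\Z^2,\qquad L_{\mathbb H}=2\Z\times\Z,
\]
while $\cN_{\mathbb R}(\alpha)=\alpha$ and $\cN_{\mathbb C}(\alpha)=\cN_{\mathbb H}(\alpha)=2\alpha$. Let $d=(a,b)$ with $a,b>0$ and $b$ even.
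\begin{enumerate}[(i)]
\item If $r=1$ and $a=b$, only $\mathbb C$ occurs, in agreement with \cite{DR78}. Here $d\in L\cap\Phi^+$, but there is no absolutely indecomposable module of dimension $d$. So the passage from $\alpha$ to $\widehat\alpha$ cannot be omitted.
\item If $a^2+b^2<2rab$, then $\mathbb R$ always occurs, $\mathbb C$ occurs exactly when $2\mid a$, and $\mathbb H$ occurs exactly when $4\mid a$.
\end{enumerate}
\end{example}

\begin{example}
Let $F$ be a number field of degree $n\geq4$, let $R=\mathbb Q\times F$, and let $N=F$, viewed as an $(F,\mathbb Q)$-bimodule. Then $Q$ is a star with $n$ leaves, and $(2;1,\ldots,1)$ is an indivisible imaginary root. A quaternion division algebra with centre $\mathbb Q$ occurs in dimension $(4;2,\ldots,2)$ if and only if $F$ splits it.
\end{example}

\section{Reflections and the fundamental region}\label{reflections}
In this section we prove the cases of Theorem \ref{absolute} that need no change of orientation other than a reflection at a sink or a source. We follow Kac's plan \cite{Kac80}, using the reflection functors of \cite{DR76}. By Fact \ref{kac}, both $a_N(\alpha)$ and $c(\alpha)$ vanish unless $\alpha\in L\cap\Phi^+$.

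\subsection{The fundamental region}
\begin{lemma}\label{base}
If $\alpha\in L\cap\mathcal F$, then $a_N(\alpha)=c(\alpha)$.
\end{lemma}
\begin{proof}
Suppose first that $\alpha=\widehat\alpha$. Let $V$ be the $R$-module of dimension $\alpha$, and put $B:=\End_R(V)$ and $M:=M(N,V)$. Then $\dim B-\dim M=q(\alpha)\leq0$. By Fact \ref{fund}, the points of $\overline M$ with centralizer $\kb$ form a nonempty open set. Every orbit in $\overline M$ has dimension at most $\dim B-1<\dim M$. Lemma \ref{avoid} therefore gives $|k|$ pairwise nonisomorphic modules of dimension $\alpha$ with endomorphism algebra $k$. There are at most $|M|=|k|$ modules of dimension $\alpha$ in all.

It remains to treat $\alpha=n\delta$ as in Fact \ref{fund}(ii). If $X$ is absolutely indecomposable of dimension $\alpha$, then the unique submodule of $\overline X$ of dimension $\delta$ is $\Gamma$-stable. It descends to $k$, so $\delta\in L$.

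Conversely, let $\delta\in L$, and form $V$, $B$ and $M$ for $\delta$. Let $Z=(V,z)$ be one of the $|k|$ modules with endomorphism algebra $k$ found above. Choose $\zeta\in M\setminus[B,z]$, and let $Z_n$ be $V\otimes k[t]/(t^n)$ with structure map $z+t\zeta$. The module $\overline{Z_n}$ is filtered by the submodules $t^i\overline{Z_n}$. All the quotients are isomorphic to $\overline Z$, and two consecutive quotients form a nonsplit extension.

Consider a nonzero map $\overline Z\to\overline{Z_n}$, and the smallest term of the filtration containing its image. The map induces an isomorphism onto the top quotient of this term. This splits one of the above extensions unless the term is $t^{n-1}\overline{Z_n}$. Thus $\Hom(\overline Z,\overline{Z_n})$ is one-dimensional. Every nonzero direct summand of $\overline{Z_n}$ receives a nonzero map from $\overline Z$, induced by the smallest term of the filtration that projects nontrivially to it. So $\overline{Z_n}$ is indecomposable.

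Finally, $\overline Z$ is the unique submodule of $\overline{Z_n}$ of dimension $\delta$, so $Z_n$ determines $Z$ by Fact \ref{sep}(iii). Hence $a_N(\alpha)=|k|$.
\end{proof}

\subsection{Reflections}
Let $O\subset I$ be a $\Gamma$-orbit and let $\varepsilon\in R$ be the corresponding central idempotent. We call $O$ a \emph{sink} if $N\varepsilon=0$ and a \emph{source} if $\varepsilon N=0$. In these cases we write $N^O$ for the bimodule obtained from $N$ by dualizing the summand $\varepsilon N$, respectively $N\varepsilon$.

\begin{lemma}\label{step}
Let $\alpha\in L\cap\Phi^+$ satisfy $(\alpha,e_u)>0$, and put $O:=\Gamma u$. Then no arrow has both ends in $O$, and the following hold.
\begin{enumerate}[(i)]
\item If $\alpha$ is supported on $O$, then $a_N(\alpha)=c(\alpha)=1$.
\item Otherwise $\beta:=\big(\prod_{v\in O}s_v\big)(\alpha)$ lies in $L\cap\Phi^+$, has smaller height than $\alpha$, and satisfies $c(\beta)=c(\alpha)$. If moreover $O$ is a sink or a source, then $a_N(\alpha)=a_{N^O}(\beta)$.
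\end{enumerate}
\end{lemma}
\begin{proof}
If some arrow had both ends in $O$, then by transitivity one such arrow would start at $u$ and one would end at $u$. As $\alpha$ is constant on $O$, this would force $(\alpha,e_u)\leq0$.

In case (i), $\alpha$ is a root with connected support in $O$, so $\alpha=e_u$. The unique module of this dimension is absolutely simple.

In case (ii), put $s:=\prod_{v\in O}s_v$. The coordinates of $\alpha$ outside $O$ are unchanged by each $s_v$ and are not all zero, so $\beta\in\Phi^+$. Its height is smaller because $(\alpha,e_v)=(\alpha,e_u)>0$ for all $v\in O$. For every $R$-module $V$ we have
\[
s(\dv V)=\dv V-2\dv(\varepsilon V)+\dv\big((\varepsilon N\oplus(N\varepsilon)^*)\otimes_RV\big).
\]
So $s$ is an involution of $\Z^I$ preserving both $L$ and $q$, and $c(\beta)=c(\alpha)$.

Let $O$ be a sink. In an indecomposable module not supported on $O$, the map $\varepsilon N\otimes_RV\to\varepsilon V$ is surjective, since a complement of its image is a direct summand. Replace $\varepsilon V$ by the kernel $U$ of this map. By adjunction, the inclusion $U\to\varepsilon N\otimes_RV$ is a structure map for the bimodule $(\varepsilon N)^*$. This construction is an equivalence between the $T_R(N)$-modules for which the first map is surjective and the $T_R(N^O)$-modules for which the second is injective. Injectivity likewise holds for every indecomposable module not supported on $O$. The equivalence preserves endomorphism algebras and acts by $s$ on dimension vectors. For a source we use its inverse.
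\end{proof}

\subsection{Simple bimodules over semisimple algebras}
\begin{notation}
Let $A$ be a finite dimensional $k$-algebra and let $M$ be an $A$-bimodule. We write $a(A,M)$ for the number of orbits of $A^\times$, acting by conjugation, on the set of those $x\in M$ whose centralizer $\{b\in A:bx=xb\}$ is absolutely local.
\end{notation}

\begin{proposition}\label{terminal}
If $B$ is semisimple and $S$ is a simple $B$-bimodule, then $a(B,S)=a(B,S^*)$.
\end{proposition}
\begin{proof}
Theorem \ref{absolute} holds when $R$ is simple, by Lemma \ref{base} and Lemma \ref{step}(i). It also holds when $R=R_1\times R_2$ with $R_1,R_2$ simple and $N=R_1NR_2$. Indeed, each of the two orbits is then a sink or a source, and $N^O$ has the same form with the factors exchanged. So Lemmas \ref{base} and \ref{step} give the result by induction on the height.

If some simple factor of $B$ annihilates $S$ on both sides, then all centralizers contain a nontrivial idempotent, and both numbers are zero. Otherwise write $B=\End_R(V)$ with $R$ semisimple and $V$ faithful. By Morita theory and \eqref{dualspace}, we have $S\cong M(N,V)$ for an $R$-bimodule $N$, and $S^*\cong M(N^*,V)$. The species $(R,N)$ and $(R,N^*)$ are of the kind just treated. They have the same lattice $L$ and the same form $q$, so both numbers equal $c(\dv V)$.
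\end{proof}

\section{Duality for bimodules}\label{dualitysection}
This section supplies the change of orientation.

\begin{theorem}\label{duality}
For every finite dimensional $k$-algebra $A$ and every $A$-bimodule $M$, we have $a(A,M)=a(A,M^*)$.
\end{theorem}

\subsection{Strategy of the proof}
Over a finite field, statements of this kind come from the Fourier transform \cite{Kac83,KR}. We link $M$ with $M^*$ through the equation $\eta([b,x])=0$, $b\in A$, on pairs $(x,\eta)\in M\times M^*$. This is the equation used by V.~Pyasetskii \cite{Pya} to match orbits, and its deformation was used by W.~Crawley-Boevey \cite{CB} to compare orientations of a quiver. We dualize one simple subquotient of $M$ at a time and shrink the algebra to the centralizer of all the other data, much as in Belitskii's reduction algorithm (see \cite{Ser}). For a simple subquotient, either the radical leaves at most one orbit on each side, or it can be discarded and Proposition \ref{terminal} applies.

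The bimodule structure on $M^*$ is $(b\eta b')(x)=\eta(b'xb)$, so that $[b,\eta](x)=-\eta([b,x])$. We write $P^\perp\subset M^*$ for the annihilator of a subspace $P\subset M$.

\begin{definition}
A \emph{window} $(B,P',P,x_0,\eta_0)$ consists of a unital subalgebra $B\subset A$, two $B$-subbimodules $P'\subset P\subset M$, and elements $x_0\in M$ and $\eta_0\in M^*$ such that
\[
[B,x_0]\subset P,\qquad[B,\eta_0]\subset P'^{\perp}.
\]
Its \emph{left space} and its \emph{right space} are
\[
\cT:=(x_0+P)/P',\qquad\cT^*:=(\eta_0+P'^{\perp})/P^\perp.
\]
\end{definition}
These are affine spaces over $S:=P/P'$ and $S^*$, and $B^\times$ acts on both by conjugation. The formula
\[
\mu(x,\eta)(b):=\eta([b,x])
\]
gives a well-defined $B^\times$-equivariant map $\mu:\cT\times\cT^*\to B^*$. For $x\in\cT$ and $\eta\in\cT^*$ we have the subalgebras
\[
B_x:=\{b\in B:[b,x]\in P'\},\qquad B_\eta:=\{b\in B:[b,\eta]\in P^\perp\}.
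\]
Their unit groups are the stabilizers of $x$ and $\eta$. The restriction of $\mu(x,\eta)$ to $B_x$ does not depend on $\eta$, and its restriction to $B_\eta$ does not depend on $x$.

\begin{definition}
A point $x\in\cT$ is \emph{good} if $B_x$ is absolutely local and $\mu(x,\eta)$ vanishes on $B_x$. Good points of $\cT^*$ are defined in the same way, using $B_\eta$.
\end{definition}
The linear map $B\to S$, $b\mapsto[b,x]$, has kernel $B_x$. So by varying $\eta$ we can add to $\mu(x,\eta)$ any functional that vanishes on $B_x$. Consequently
\begin{equation}\label{lift}
\mu(x,\cdot)\text{ vanishes on }B_x\iff\mu(x,\eta)=0\text{ for some }\eta\in\cT^*.
\end{equation}
Note that $(B,P^\perp,P'^{\perp},\eta_0,x_0)$ is a window for $M^*$, in which the two spaces are exchanged and $\mu$ changes sign.

\begin{proposition}\label{window}
For every window, $\cT$ and $\cT^*$ contain the same number of $B^\times$-orbits of good points.
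\end{proposition}
Theorem \ref{duality} is the case of the window $(A,0,M,0,0)$, for which the vanishing conditions are automatic. We prove Proposition \ref{window} by induction on $\dim S$. If $S=0$, both spaces are points, both subalgebras equal $B$, and the two conditions coincide.

\subsection{Reduction to a simple bimodule}
Suppose that there is a $B$-subbimodule $P''$ with $P'\subsetneq P''\subsetneq P$. Consider
\[
\cT'':=(x_0+P)/P''\times(\eta_0+P'^{\perp})/P''^{\perp}.
\]
For a point of $\cT''$ represented by $(x,\eta)$, put
\[
B_1:=\{b\in B:[b,x]\in P''\},\qquad B_2:=\{b\in B:[b,\eta]\in P''^{\perp}\}.
\]
Call the point good if $B_1\cap B_2$ is absolutely local and $\eta([b,x])=0$ for all $b\in B_1\cap B_2$. This does not depend on the representatives.

Both $\cT$ and $\cT''$ map equivariantly to $(x_0+P)/P''$. The stabilizer of the class of $x$ is $B_1^\times$. The two fibres over this class are the left and the right space of the window $(B_1,P',P'',x,\eta_0)$, with the same good points. Apply the induction hypothesis to this window and sum over the $B^\times$-orbits in $(x_0+P)/P''$. It follows that $\cT$ and $\cT''$ have equally many good orbits.

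In the same way, $\cT''$ and $\cT^*$ map to $(\eta_0+P'^{\perp})/P''^{\perp}$. Their fibres over the class of $\eta$ are the left and the right space of the window $(B_2,P'',P,x_0,\eta)$. So $\cT''$ and $\cT^*$ also have equally many good orbits.

\subsection{Removing the radical}
Now let $S$ be a simple $B$-bimodule and put $J:=\rad B$. Then $JP+PJ\subset P'$. Define
\[
\varphi:J\to S,\quad\varphi(j):=[j,x],\qquad\psi:J\to S^*,\quad\psi(j)(s):=\eta([j,s]).
\]
These maps do not depend on $x\in\cT$ and $\eta\in\cT^*$. Modulo $P'$ we have $[bj,x]=b[j,x]+[b,x]j\equiv b[j,x]$, and similarly $[jb,x]\equiv[j,x]b$. So $\varphi$ is a map of $B$-bimodules, and by symmetry so is $\psi$. Hence each of them is zero or surjective. For $j\in J$ and $s\in S$ we have
\begin{equation}\label{translate}
(1+j)x(1+j)^{-1}=x+\varphi(j),\qquad\mu(x+s,\eta)(j)=\mu(x,\eta)(j)+\psi(j)(s).
\end{equation}

\begin{lemma}\label{active}
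Suppose that $\varphi\neq0$ or $\psi\neq0$. If $B$ is absolutely local and $\mu^{-1}(0)\neq\emptyset$, then each of $\cT$ and $\cT^*$ has exactly one good orbit. Otherwise neither has a good point.
\end{lemma}
\begin{proof}
The statement is symmetric, so it is enough to consider $\cT$.

Suppose that $\varphi$ is surjective. By \eqref{translate}, $\cT$ is a single orbit. Moreover $B=B_x+J$, so $B_x$ is absolutely local if and only if $B$ is. The claim follows from \eqref{lift}.

Suppose that $\varphi=0$, so that $\psi$ is surjective. Then $J\subset B_x$ for all $x$, and $\mu(x,\eta)|_J$ does not depend on $\eta$. By \eqref{translate}, it vanishes for at most one $x$. Only this point can be good or can occur in $\mu^{-1}(0)$. Being unique, it is fixed by $B^\times$. Since $k$ is infinite, $B$ is spanned by its units, so $B_x=B$. The claim again follows from \eqref{lift}.
\end{proof}

\begin{lemma}\label{inactive}
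Proposition \ref{window} holds if $\varphi=0$ and $\psi=0$.
\end{lemma}
\begin{proof}
In this case $J$ lies in every $B_x$ and every $B_\eta$, and $\mu(x,\eta)|_J$ is constant. If it is nonzero, there are no good points. Assume that it is zero.

Write $B=B_0\oplus J$ with $B_0$ semisimple. The derivations $b\mapsto[b,x_0]\in P$ and $b\mapsto[b,\eta_0]\in P'^{\perp}$ of $B_0$ are inner by Fact \ref{sep}(ii). After changing $x_0$ and $\eta_0$ within their cosets, we may therefore assume that both commute with $B_0$. Taking them as origins identifies $\cT$ with $S$ and $\cT^*$ with $S^*$, and $B^\times$ acts through the linear action of $B_0^\times$.

For $s\in S$ we have $B_{x_0+s}=C\oplus J$, where $C$ is the centralizer of $s$ in $B_0$. This algebra is absolutely local if and only if $C$ is. The functional $\mu(x_0+s,\eta_0)$ vanishes on $J$ by assumption, and on $B_0$ because $\eta_0$ commutes with $B_0$. So $\cT$ has $a(B_0,S)$ good orbits. By symmetry $\cT^*$ has $a(B_0,S^*)$ good orbits, and these numbers agree by Proposition \ref{terminal}.
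\end{proof}
Lemmas \ref{active} and \ref{inactive} complete the induction. This proves Proposition \ref{window} and Theorem \ref{duality}.

\subsection{Completing the proof of Theorem \ref{absolute}}
\begin{corollary}\label{orientation}
If $N=N_1\oplus N_2$, then $a_N(\alpha)=a_{N_1\oplus N_2^*}(\alpha)$ for all $\alpha$.
\end{corollary}
\begin{proof}
Let $X$ run over the isomorphism classes of $T_R(N_1)$-modules of dimension $\alpha$. Sor each $X$, let $V$ be the underlying $R$-module. Sorting $T_R(N)$-modules by their restrictions to $T_R(N_1)$ gives
\[
a_N(\alpha)=\sum_Xa\big(\End(X),M(N_2,V)\big).
\]
The same formula holds with $N_2^*$ in place of $N_2$. Now apply \eqref{dualspace} and Theorem \ref{duality}.
\end{proof}

We prove Theorem \ref{absolute} for all species at once, by induction on the height of $\alpha\in L\cap\Phi^+$. By Lemma \ref{base} and Lemma \ref{step}(i), we may assume that we are in the situation of Lemma \ref{step}(ii). Since $\varepsilon N\varepsilon=0$, the orbit $O$ is a sink for $N':=N(1-\varepsilon)\oplus(N\varepsilon)^*$. The function $c$ is the same for $N$, $N'$ and $(N')^O$. Corollary \ref{orientation}, Lemma \ref{step} and the induction hypothesis give
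\[
a_N(\alpha)=a_{N'}(\alpha)=a_{(N')^O}(\beta)=c(\beta)=c(\alpha).
\]
This proves Theorem \ref{absolute}.\qed

\section{Counting modules with a given residue algebra}\label{descent}
In this section we deduce Theorem \ref{main}. We keep the notation of Section \ref{prescribe}. Absolute indecomposability of $\Lambda_D$-modules always refers to the ground field $K$.

\subsection{Reduction to $\Lambda_D$}
For a $\Lambda_D$-module $Y$, write $Y\otimes_K\kb=\widetilde Y\otimes_{\kb}\kb^{\,m}$, where $\widetilde Y$ is a $\overline\Lambda$-module. Its dimension vector $\alpha$ is the dimension vector of $Y$ over $\Lambda_D$. The restriction $Y|_\Lambda$ satisfies
\begin{equation}\label{restriction}
\overline{Y|_\Lambda}\cong\bigoplus_{\sigma\in\Gamma/\Gamma_K}(\sigma\widetilde Y)^{\oplus m},\qquad\dv(Y|_\Lambda)=\cN_D(\alpha).
\end{equation}
Call $Y$ \emph{primitive} if it is absolutely indecomposable and $\sigma\widetilde Y\not\cong\widetilde Y$ for all $\sigma\in\Gamma\setminus\Gamma_K$. The next lemma extends the correspondence with Galois orbits in \cite{DD,Fei} to noncommutative $D$.

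\begin{lemma}\label{restrict}
The indecomposable $\Lambda$-modules $X$ with $\Delta(X)\cong D$ are exactly the restrictions of the primitive $\Lambda_D$-modules.
\end{lemma}
\begin{proof}
By Fact \ref{sep}(i), for any $\Lambda$-module $X$, the algebra $\End(X)/\rad\End(X)$ becomes over $\kb$ a product of matrix algebras. There is one factor for each isomorphism class of indecomposable summands of $\overline X$, and its size is the multiplicity of that summand.

If $X=Y|_\Lambda$ with $Y$ primitive, then by \eqref{restriction} this algebra has dimension $m^2[K:k]=\dim_kD$. It contains $D$, so it equals $D$.

Conversely, let $\Delta(X)\cong D$. By Fact \ref{sep}(i) we can write $\End(X)=D\oplus J$ with $J$ the radical. This makes $X$ a $\Lambda_D$-module $Y$. Its endomorphism algebra is the centralizer of $D$ in $D\oplus J$, which is the sum of $K$ and a nilpotent ideal. So $Y$ is absolutely indecomposable. Since $\overline D$ has $[K:k]$ simple factors, the modules $\sigma\widetilde Y$ in \eqref{restriction} are pairwise nonisomorphic.
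\end{proof}

\subsection{Primitive modules for imaginary roots}
To obtain primitive modules we move in a rational family. The idea of prescribing the size of a Galois orbit by varying a parameter is used in \cite{Fei}. We produce the family by applying Theorem \ref{absolute} over a large field.

\begin{proposition}\label{primitive}
Let $\alpha\in\Phi^+$ be imaginary with $\widehat\alpha\in L_D$. Then there are $|k|$ primitive $\Lambda_D$-modules of dimension $\alpha$.
\end{proposition}
\begin{proof}
Let $M$ be the $K$-vector space of $\Lambda_D$-module structures on the $(R\otimes D)$-module of dimension $\alpha$, and put $M_{\kb}:=M\otimes_K\kb$. Each orbit in $M_{\kb}$ is constructible, and so is the set of indecomposable points. The formation of these sets commutes with extensions of the algebraically closed field.

Let $\Omega$ be the perfect closure of $K(T)$, where $T$ is a set of indeterminates with $|T|>|k|$. The algebra $\Lambda_D\otimes_K\Omega$ has quiver $Q$, and its lattice contains $L_D$. By Theorem \ref{absolute} it has $|\Omega|>|k|$ absolutely indecomposable modules of dimension $\alpha$. They remain pairwise nonisomorphic over $\overline\Omega$, whereas $M_{\kb}$ has only $|k|$ points. So some absolutely indecomposable $y\in M\otimes_K\Omega$ is not isomorphic over $\overline\Omega$ to any point of $M_{\kb}$.

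The coordinates of $y$ lie in a purely transcendental extension $K(t_1,\ldots,t_r)$. Indeed, take for the $t_i$ finitely many elements of $T$, or in characteristic $p$ suitable $p$-power roots of them. Thus $y$ is a rational map $\mathbb A^r\dashrightarrow M_{\kb}$ defined over $K$. It is regular with indecomposable values on a dense open set $U$, and the preimage of every orbit is not dense. Let $\widetilde Y_t$, $t\in U$, be the corresponding $\overline\Lambda$-modules.

Choose representatives $\sigma$ for $\Gamma/\Gamma_K$, including the identity. Applying $\sigma$ to the coefficients of our family gives a family $\widetilde Y^\sigma$ on $\sigma U$ with $\sigma(\widetilde Y_t)\cong\widetilde Y^\sigma_{\sigma t}$. The set
\[
Z_\sigma:=\{(t,t')\in U\times\sigma U:\widetilde Y_t\cong\widetilde Y^\sigma_{t'}\}
\]
is constructible, and none of its slices with $t'$ fixed is dense. Hence $Z_\sigma$ is not dense.

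Regard $K^r$ as a $k$-vector space. It embeds in $K^r\otimes_k\kb\cong\prod_\sigma\kb^{\,r}$ by $t\mapsto(\sigma t)_\sigma$. Let $\Sigma$ be any set of fewer than $|k|$ isomorphism classes of $\overline\Lambda$-modules. By Lemma \ref{avoid}, there is $t\in K^r\cap U$ such that $\widetilde Y_t\notin\Sigma$ and $(t,\sigma t)\notin Z_\sigma$ for all $\sigma\neq1$. Then $y(t)\in M$ is a primitive module with $\widetilde Y_t\notin\Sigma$. As $\Sigma$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}
By Lemma \ref{restrict}, \eqref{restriction} and Theorem \ref{absolute} for $\Lambda_D$, the modules counted by $\nu(d,D)$ are the restrictions of the primitive modules with dimension vector in $\cR(d,D)$. By \eqref{restriction} and Fact \ref{sep}(iii), two primitive modules $Y$ and $Y'$ have isomorphic restrictions if and only if $\widetilde Y$ and $\widetilde{Y'}$ are $\Gamma$-conjugate. In particular, restriction is finite-to-one. Part (i) now follows from Proposition \ref{primitive}.

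In part (ii), each $\alpha\in\cR(d,D)$ is real, so it is the dimension vector of a unique absolutely indecomposable $\Lambda_D$-module $Y_\alpha$. By Fact \ref{kac}, we have $\sigma\widetilde Y_\alpha\cong\widetilde Y_{\alpha'}$ if and only if $\sigma\alpha=\alpha'$. So $Y_\alpha$ is primitive exactly when the stabilizer of $\alpha$ is $\Gamma_K$, and two such modules have the same restriction exactly when their roots are $\Gamma$-conjugate. This proves Theorem \ref{main}.\qed

\subsection{Comparison between different fields}
Let $k$ be a number field. For each place $v$ choose an embedding $\kb\to\overline{k_v}$. It identifies the quiver of $\Lambda\otimes_kk_v$ with $Q$. We obtain a Hasse principle.

\begin{corollary}
Let $\alpha\in\Z^I$ be $\Gamma$-invariant. Then $\Lambda$ has an absolutely indecomposable module of dimension $\alpha$ if and only if $\Lambda\otimes_kk_v$ has one for every place $v$.
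\end{corollary}
\begin{proof}
We may assume that $\alpha\in\Phi^+$. By Theorem \ref{absolute}, the global condition says that the index of $R_u$ divides $\widehat\alpha_u$ for all $u$. As $u$ runs through a $\Gamma$-orbit, the chosen embedding induces all the places above $v$ of the corresponding centre. So the local conditions say that all local indices of $R_u$ divide $\widehat\alpha_u$. By the Albert--Brauer--Hasse--Noether theorem, the index is the least common multiple of the local indices (see \cite[Chapter 18]{Pie}).
\end{proof}

\section{Special case of quivers}
For path algebras, Theorem \ref{main} reduces to a single divisibility condition.

\begin{corollary}\label{quivers}
Let $Q$ be a finite quiver, let $\Lambda=kQ$, and let $d\in\Z^I$ be nonzero, with $g:=\gcd_u(d_u)$. Then:
\begin{enumerate}[(i)]
\item $\nu(d,D)=1$ if $d$ is a real positive root and $D=k$;
\item $\nu(d,D)=|k|$ if $d\in\Phi^+$, $q(d)=0$, and $D$ is a field whose degree over $k$ divides $g$;
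\item $\nu(d,D)=|k|$ if $d\in\Phi^+$, $q(d)<0$, and $\dim_kD$ divides $g$.
\end{enumerate}
In all other cases $\nu(d,D)=0$.
\end{corollary}
\begin{proof}
Here $\Gamma$ acts trivially on $I$, so $L_D=m\Z^I$ and $\cN_D(\alpha)=m[K:k]\alpha$. Thus the only possible element of $\cR(d,D)$ is $\alpha=d/(m[K:k])$, and it lies in $L_D$ exactly when $\dim_kD=m^2[K:k]$ divides $g$.

Suppose that $\alpha$ is a real root. It is indivisible, so $\alpha\in L_D$ forces $m=1$. Its stabilizer is $\Gamma$, so it contributes in Theorem \ref{main}(ii) only if $K=k$. This gives (i).

By the definition of imaginary roots, the integral vector $\alpha$ is an imaginary root if and only if $d$ is. If $q(d)<0$, then $\widehat\alpha=\alpha$, and we obtain (iii). If $q(d)=0$, then $\widehat\alpha$ is indivisible and lies in $L_D$ exactly when $m=1$. This gives (ii).
\end{proof}

\begin{remark}\label{imperfect}
The assumption that $k$ is perfect cannot be removed. The residue algebras of the indecomposable modules over the Kronecker quiver are simple field extensions of $k$. For $k=\mathbb F_p(x,y)$, the field $k^{1/p}$ has degree $p^2$ and is not a simple extension. So it does not occur in dimension $(p^2,p^2)$, contrary to what Corollary \ref{quivers}(ii) would predict.
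\end{remark}

\end{document}
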